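\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\step}[1]{\medskip\noindent{\bf step #1}}
\def\pa{\partial}\def\ep{\varepsilon}\def\la{\langle}\def\ra{\rangle}
\def\RR{\mathbb R}\def\CC{\mathbb C}\def\mm{\mathfrak m}
\def\cL{\mathcal L}\def\cR{\mathcal R}\def\cD{\mathcal D}\def\cA{\mathcal A}
\def\cN{\mathcal N}\def\cJ{\mathcal J}\def\cG{\mathcal G}\def\cV{\mathcal V}
\def\cE{\mathcal E}\def\cP{\mathcal P}\def\OS{O_{\mathcal S}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Supersonic collapse for the vectorial Zakharov system]{On supersonic collapse for the three dimensional vectorial Zakharov system}
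\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the vectorial Zakharov system of Langmuir turbulence
$$i\pa_tE+\nabla\dv E-\alpha\curl\curl E=nE,\qquad \pa_t^2n-\Delta n=\Delta|E|^2$$
on $\RR^3$, in the physical regime of large $\alpha$. For every value of the mass, we construct $\mathcal C^\infty$ finite energy data whose solution concentrates all its mass at one point in finite time, at the supersonic scale $(T-t)^{2/3}$ predicted by Zakharov in 1972. Such solutions were known for the scalar model $\alpha=1$. The singularity is driven by a {\em front mechanism} in which the acoustic term becomes a perturbation. Unlike in the scalar model, the ground state of the collapsing cavity is triple, and none of its elements has a radial intensity. The collapse is sustained by a {\em rotation of the polarization} at a diverging speed.
\end{abstract}

\maketitle

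\section{Introduction}

We consider the vectorial Zakharov system
\be\label{vz}
(\text{VZ})\ \ \left|\begin{array}{l}i\pa_tE-\cL E=nE,\ \ \cL=-\nabla\dv+\alpha\curl\curl\\ \pa_t^2n-\Delta n=\Delta|E|^2\end{array}\right.\qquad (t,x)\in[0,T)\times\RR^3.
\ee
Here $E(t,x)\in\CC^3$ is the envelope of the electric field in a plasma and $n(t,x)\in\RR$ is the fluctuation of the ion density \cite{Z,SS,Te}. The parameter $\alpha=c^2/(3v_e^2)$ compares the speed of light with the thermal speed of the electrons, and is large.

\subsection{Cauchy theory and scaling}
Smooth data launch a unique local smooth solution, see \cite{SS,CCS}. The flow preserves
\begin{align*}
\textit{mass:}&\quad\int|E|^2,\\
\textit{energy:}&\quad\int|\dv E|^2+\alpha|\curl E|^2+n|E|^2+\tfrac12n^2+\tfrac12|\nabla\Delta^{-1}\pa_tn|^2.
\end{align*}
There is no scaling symmetry. One appears if $\Delta n$ is neglected against $\pa_t^2n$ and $i\pa_t$ is replaced by a slowly varying frequency. On this basis Zakharov \cite{Z} predicted that a density cavity filled with Langmuir waves collapses according to
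\be\label{law}
|E|\sim(T-t)^{-1},\qquad n\sim-(T-t)^{-\frac43},\qquad |x|\sim(T-t)^{\frac23}.
\ee
This {\em supersonic collapse} is the basic dissipation mechanism in the theory of strong Langmuir turbulence.

\subsection{Known blow up dynamics}
The rigorous theory has mostly dealt with $\alpha=1$. Then $\cL=-\Delta$ and one may take $E$ parallel to a fixed vector.

\medskip\noindent{\bf Scalar model}. In dimension two, Glangetas and Merle \cite{GM} found self similar blow up solutions, whose stability is studied in \cite{GLM}. In dimension four, Krieger and Schmid \cite{KS} obtained blow up by concentration of a soliton. In dimension three, Merle \cite{Me} showed that radial solutions of negative energy blow up in finite or infinite time, and Liu \cite{Liu} has just proved that the time is finite. Radial profiles for \eqref{law} were computed in \cite{ZS} and constructed by Masselin \cite{Ma}. The closest result to ours is the recent theorem of Yin \cite{Yin}, who built smooth radial solutions of the scalar model obeying \eqref{law}.

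\medskip\noindent{\bf Vectorial problem}. For $\alpha\ne1$ the scalar reduction is lost, and so is spherical symmetry. Indeed the cavity is dug at a maximum of $|E|$, whereas a spherically symmetric vector field vanishes at the origin. Simulations \cite{PSSW} display \eqref{law} with an anisotropic cavity. Lower bounds on the blow up rate are discussed in the survey \cite{CCS}. We know of no earlier construction of a solution obeying \eqref{law} for any $\alpha\neq1$.

\subsection{Statement of the result}
We show that the predicted collapse does occur for \eqref{vz} in the physical range of $\alpha$. Let $R_\varphi$ be the rotation of angle $\varphi$ about $e_3$.

\begin{theorem}[Existence of supersonic Langmuir collapse]\label{main}
There exists $\alpha_0>1$ such that the following holds for all $\alpha\ge\alpha_0$ and $\mm>0$. There are $T>0$ and a finite energy solution $(E,n)\in\mathcal C^\infty([0,T),\cap_kH^k)$ of \eqref{vz}, of mass $\mm$, which blows up at time $T$ with
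\be\label{asym}
\left|\begin{array}{l}
E(t,x)=\dfrac1{T-t}\left[\Phi\big(e^{i\theta(t)}R_{\varphi(t)}c_*\big)+o(1)\right](y)\\[3mm]
n(t,x)=\dfrac1{(T-t)^{4/3}}\left[N_P+o(1)\right](y)
\end{array}\right.,\qquad y=\frac x{(T-t)^{2/3}}.
\ee
The first error tends to zero in every $H^k_y$, the second in $L^\infty_y$. The potential $N_P$ is smooth and radial with $N_P(0)<0$. The map $\Phi$ is a linear isometry from $\CC^3$ onto the space of even eigenfunctions of $\cL+N_P$ for an eigenvalue $-\lambda<0$, and $|c_*|^2=\mm$. For some $\Omega_0>0$,
$$\theta(t)\sim3\lambda(T-t)^{-\frac13},\qquad\varphi(t)\sim-9\Omega_0(T-t)^{-\frac19}.$$
In particular $\|E(t)\|_{L^\infty}\sim C(T-t)^{-1}$ with $C>0$, and $|E(t)|^2\rightharpoonup\mm\delta_0$.
\end{theorem}

\noindent{\bf Comments on the result.}

\medskip\noindent{\em 1. The front}. We borrow the guiding idea of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. A renormalization which is not a symmetry of the equation places a decaying factor in front of a Laplacian, and the limiting system supplies a self similar profile. As in \cite{MRRS}, this profile has to be $\mathcal C^\infty$ at a degenerate point of its ODE, because the linearized limiting operator is only under control at high regularity. The discarded term is the quantum pressure in \cite{MRRS}, and the ion pressure here.

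\medskip\noindent{\em 2. Rotating polarization}. The intensity $|\Phi c|^2$ is never radial, but the sum of the intensities of three orthogonal states is. The use of such a triplet to obtain a radial profile equation goes back to Zakharov and Shur \cite{ZS}. It describes a statistical mixture, not a solution of \eqref{vz}. Our main observation is that a {\em single} field reproduces the mixture on average if it rotates fast enough. The rotation is maintained by a quadrupolar deformation of the cavity, of relative size $(T-t)^{2/9}$, which the field itself creates. The resulting third time scale has no counterpart in the scalar model.

\medskip\noindent{\em 3. Restriction on the parameter}. The largeness of $\alpha$ is used only to construct the profile, in Theorem \ref{profile}. No numerical computation is involved, and $\alpha_0$ is not explicit. We do not treat the electrostatic evolution $\alpha=\infty$, whose modes decay only algebraically.

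\medskip\noindent{\em 4. Stability}. The finite dimensional system which governs the rotation has exponentially growing modes. We make no stability claim, and our solutions are not the anisotropic ones seen in \cite{PSSW}.

\medskip\noindent{\em 5. Other borrowed ideas}. Shooting from a resonance at which a Taylor coefficient diverges is in the spirit of \cite{Ma,MRRS2}. From Shao, Wei and Zhang \cite{SWZ} we take the scheme of expanding a front to infinite order, with logarithms generated by a meromorphic inverse, and then solving from the blow up time.

\medskip
Section \ref{s2} introduces the rotating front and outlines the argument. The profile is built in section \ref{s3}, the rotating state in section \ref{s4}, and an approximate solution in section \ref{s5}. Section \ref{s6} inverts the linearized flow, and section \ref{s7} concludes.

\subsection*{Notations}
We write $\la f,g\ra=\int f\cdot\bar g$, and use the same bracket on $\CC^3$. We let $S:S'={\rm tr}(SS')$, $\Lambda=y\cdot\nabla$, $D=t\pa_t$ and $\hat y=y/|y|$. The space of real symmetric traceless $3\times3$ matrices is $\mathbb S$. Scalars and electric fields are always {\em even} in space.

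The generator of the rotations $R_\varphi$ acts on vectors, matrices, scalars and vector fields by
$$\cR c=e_3\times c,\quad\cR S=[\cR,S],\quad\cR f=-(e_3\times y)\cdot\nabla f,\quad\cR U=e_3\times U-(e_3\times y)\cdot\nabla U.$$
We split $f=f^\circ+f^\sharp$, where $f^\circ$ is the average over these rotations.

The class $S^m$ consists of functions with $|\pa^\gamma f|\lesssim_\gamma(1+|y|)^{m-|\gamma|}$. A time dependent function, or an integral operator, is $\OS(\ep^a)$ if it, or its kernel, is $O(\ep^a)$ in the Schwartz class together with all its $D$ derivatives. A function is {\em flat} if all its derivatives are $O(t^K)$ in $L^2$ for all $K$.

\section{Rotating front, profile and strategy of the proof}\label{s2}

The system is invariant under $(E,n)(t)\mapsto(\bar E,n)(T-t)$. We therefore construct a solution on $(0,t_0]$ which blows up as $t\downarrow0$.

\subsection{Renormalization}
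Given functions $\mu(t)$ and $\Omega(t)$, let
\be\label{ren}
\left|\begin{array}{l}
\ep=t^{\frac19},\quad D\theta=\ep^{-3}\mu,\quad D\varphi=\ep^{-1}\Omega,\quad y=t^{-\frac23}R_{-\varphi}x,\\
E=t^{-1}e^{i\theta}R_\varphi U(t,y),\quad n=t^{-\frac43}N(t,y).
\end{array}\right.
\ee
Then $t\pa_t$ becomes $\cD=D-\frac23\Lambda+\ep^{-1}\Omega\cR$, and \eqref{vz} becomes
\begin{gather}
\mathfrak S:=(\cL+N+\mu)U-i\ep^3(\cD-1)U=0,\label{S}\\
(\cD-\tfrac73)(\cD-\tfrac43)N-\ep^6\Delta N=\Delta|U|^2.\nonumber
\end{gather}
Note that $\cD-1-D$ is skew adjoint on $L^2$. We look for $N=N^\circ+\Delta\chi$ with $\chi^\circ=0$. The wave equation then follows from
\begin{gather}
(\cD-\tfrac73)(\cD-\tfrac43)N^\circ-\ep^6\Delta N^\circ=\Delta(|U|^2)^\circ,\label{W0}\\
(\cD-1)\cD\chi-\ep^6\Delta\chi=(|U|^2)^\sharp.\label{W1}
\end{gather}

\subsection{The profile}
A {\em dipole field} is a field of the form
\be\label{dip}
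\Phi c=a(r)(c\cdot\hat y)\hat y+b(r)\big(c-(c\cdot\hat y)\hat y\big),\qquad c\in\CC^3,\ \ r=|y|.
\ee

\begin{theorem}[Existence of a $\mathcal C^\infty$ triplet profile]\label{profile}
There exists $\alpha_0>1$ such that for all $\alpha\ge\alpha_0$ and $\mm>0$, there are $\lambda>0$, a real radial $N_P\in S^{-2}$ with $N_P(0)<0$, and real functions $a,b$ with $a^2\not\equiv b^2$, such that:

\noindent{\em 1. Localization}: \eqref{dip} defines an isometry $\Phi:\CC^3\to L^2$ with values in the Schwartz class.

\noindent{\em 2. Profile equation}: $\frac49(\Lambda+2)(\Lambda+\frac72)N_P=\mm\Delta\rho_0$, where $\rho_0=\frac13(a^2+2b^2)$.

\noindent{\em 3. Spectral property}: on even fields, $H=\cL+N_P+\lambda$ is nonnegative and $\ker H={\rm Ran}\,\Phi$.
\end{theorem}

Let $\Pi=1-\Phi\Phi^*$. Since $\lambda>0$ and $N_P$ decays, $H$ is $H^1$ coercive on ${\rm Ran}\,\Pi$, and $H^{-1}\Pi$ preserves the Schwartz class. For $S\in\mathbb S$, $c\in\CC^3$ and a real function $m$, let
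$$\rho_S=(a^2-b^2)\,S:\hat y\otimes\hat y,\qquad Q(c)=\Re(cc^*)-\tfrac13|c|^2\in\mathbb S,\qquad M[m]=\Phi^*m\Phi.$$
Then $\cR\Phi=\Phi\cR$ and $\cR\rho_S=\rho_{\cR S}$. Moreover, with a constant $\kappa>0$ given by rotation invariance,
\be\label{alg}
\left|\begin{array}{l}
|\Phi c|^2=|c|^2\rho_0+\rho_{Q(c)},\qquad M[m]:S=\la m,\rho_S\ra,\\
\la\nabla\rho_S,\nabla\rho_{S'}\ra=\kappa\,S:S',\qquad M[\Delta\rho_S]=-\kappa S.
\end{array}\right.
\ee
The matrix $\Re(cc^*)$ has rank at most two, so $Q(c)\ne0$ for $c\neq0$. However its average is $Q^\circ=Q_{33}S_0$, with $S_0={\rm diag}(-\frac12,-\frac12,1)$, and this vanishes when $|c_3|^2=\frac13|c|^2$.

\subsection{Strategy of the proof}

\step1 The profile. It is selected by a two parameter shooting argument. A convexity property of the intensity allows us to classify the ways in which a trajectory can fail, and a covering theorem produces one which does not fail.

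\step2 Fast dynamics. Take $U\approx\Phi c$ and let $\ep^2M$ be the traceless part of $M[N]$. In the time $ds=dt/(t\ep)$, and before passing to the rotating frame, \eqref{alg} gives to leading order
\be\label{fast}
i\dot c=Mc,\qquad\dot M=P,\qquad\dot P=-\kappa Q(c).
\ee
We find a uniformly rotating solution with $Q^\circ=0$, and show that its linearization is diagonalizable modulo symmetries.

\step3 Approximate solution. We correct this state to all orders in $\ep$, alternating between a finite dimensional problem for the rotation and a Fredholm problem for $N^\circ$.

\step4 Exact solution. After modulation and a normal form, the linearized flow splits into sixteen fast variables and a remainder controlled by an energy. All couplings are bounded in the time $\log t$, and are absorbed by a large power of $t$. The growing fast modes are integrated from $t_0$, and everything else from $t=0$.

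\section{Construction of the profile}\label{s3}

We prove Theorem \ref{profile}. The auxiliary letters of this section are local to it.

\subsection{The ODE}
Let $\beta=1/\alpha\le\frac12$ and $q=b-a$. In spherical coordinates, the field $\Phi e_3$ has divergence $r^{-1}d\cos\vartheta$ and curl $-\beta r^{-1}\gamma\sin\vartheta\,e_\phi$, where $d=\Lambda a-2q$ and $\beta\gamma=\Lambda b+q$. Hence $(\cL+N+\lambda)\Phi=0$ reads
\be\label{ode}
\Lambda a=d+2q,\quad\Lambda b=\beta\gamma-q,\quad\Lambda d=d-2\gamma+Va,\quad\Lambda\gamma=Vb-d,
\ee
with $V=r^2(\lambda+N)$. We normalize $a(0)=b(0)=1$. Given $G\ge0$, we close the system by
\be\label{odeN}
r^2N=G\big(h+\tfrac w2\big),\qquad h=\tfrac13(a^2+2b^2)-1,\qquad(\Lambda+\tfrac32)w=-h,\qquad w(0)=0.
\ee
Then $(\Lambda+\frac32)(r^2N)=G(\Lambda+1)h$, and so
\be\label{Neq}
(\Lambda+2)(\Lambda+\tfrac72)N=G\Delta h.
\ee
The system also makes sense for $\beta=0$. Let
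$$p=(\Lambda-2)q,\qquad\nu=(\Lambda-2)\gamma,\qquad I=\int_0^rN'(s)s^3ds.$$
Direct differentiation gives
\begin{gather}
\nu=Vb+p+5q-(2+\beta)\gamma,\label{i1}\\
(\Lambda+3)p=Vq-(1-\beta)\nu,\qquad(r\nu)'=r^3N'b+\beta V\gamma,\label{i2}\\
I=Gr\big(h+\tfrac72w\big),\qquad r^3N'=G\big(\Lambda h-\tfrac52h-\tfrac74w\big).\label{i3}
\end{gather}

\noindent\underline{Solutions near the origin}. We expand $X=(a-1,b-1,d,\gamma,w)=\sum_{j\ge1}X_jz^j$ with $z=r^2$. We fix the spatial scale by $q_1=2$ and take $G$ and $\omega=-\lambda-N(0)$ as parameters. The first order equations give
$$\gamma_1=\frac{10-\omega}{2+\beta},\quad b_1=\frac{\beta\gamma_1}2-1,\quad d_1=\beta\gamma_1-10,\quad h_1=2b_1-\frac43,\quad N(0)=\frac67Gh_1.$$
For $j\ge2$, $(2j-L)X_j$ is the coefficient of $z^j$ in a sum of terms $\lambda zX$, $X^2$, $X^3$, where $L$ is the linear part of the system. In the variables $\gamma-d$, $q$, $a+2b$, $d+2\gamma$, $w$, one finds that the eigenvalues of $L$ are $2,-3,-1$ and the roots of $x(x+\frac32)=\frac23G(1+2\beta)$.

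For $G(1+2\beta)<33$ all $X_j$ are thus determined, and $(2j-L)^{-1}$ is uniformly bounded for $j\ge3$. Comparison with the analytic solution of $Y=\zeta+\zeta^2+C(\zeta Y+Y^2+Y^3)$ shows that
\be\label{maj}
|\lambda|,|X_1|\le K\ \text{ and }\ |X_2|\le K^2\quad\Longrightarrow\quad|X_j|\le(CK)^j.
\ee
We obtain a solution, analytic in $z$, which depends continuously on $(\beta,G,\omega)$. For $\beta=0$,
$$\lambda=\tfrac{20}7G-\omega,\qquad b=1-z+kz^2+\dots,\qquad q=2z-4kz^2+\dots,\qquad h_2=\tfrac13(14k+11),$$
and \eqref{i2} gives
\be\label{k}
p=-8kz^2+\dots,\qquad\nu=\tfrac4{11}Gh_2z^2+\dots,\qquad56\big(1-\tfrac G{33}\big)k=2\omega+\tfrac43G.
\ee

We fix a rectangle $\cP=[G_0,G_1]\times[10,\omega_1]$ with $0<G_0<G_1<33$, to be chosen later. For small $\beta$, the functions $q,-p,b,\nu,I$ are positive on an interval $(0,r_{\min}]$ independent of $(G,\omega)\in\cP$. We call the solution {\em admissible} on $(0,r_0]$ if
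\be\label{adm}
q\ge0,\qquad p\le0,\qquad b\ge0,\qquad\gamma\le0\qquad\text{on }(0,r_0].
\ee
In that case $b$ and $q/r^2$ are nonincreasing, and $-\Lambda b\ge q$. Hence
\be\label{basic}
q\le2(1-b),\quad q(r)\le3\big(b(\tfrac r2)-b(r)\big),\quad|a|\le2,\quad w\le\tfrac23,\quad r^2|N|+r^{-1}|I|\lesssim1.
\ee
In particular the solution can be continued as long as it is admissible.

\subsection{Convexity and exit}
We do not know that $N$ is monotone. The following weaker property is enough.

\begin{lemma}[Convexity]\label{conv}
Assume \eqref{adm} and $\beta\nu\ge0$ on $(0,r_0]$. Then $I\ge0$ on $(0,r_0]$. If moreover $p(r_0)=0$, then $N'(r_0)\ge0$.
\end{lemma}

\begin{proof}
The functions $u=q/z$ and $v=-\beta\gamma/z$ are nonnegative and nonincreasing, and $-2\pa_zb=u+v$. Extend them beyond $r_0^2$ as constants until $b$ vanishes, and then by zero. For $z<r_0^2$ we obtain
$$(a,b)=\int\Big(1-\frac{\tau z}\zeta,\,1-\frac z\zeta\Big){\bf 1}_{z<\zeta}\,d\pi(\tau,\zeta),\qquad\tau\in\{1,3\},\ \ \zeta\in(0,\infty].$$
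Here $\pi$ is the probability measure with $d\pi(3,\cdot)=-\frac\zeta2du$, $d\pi(1,\cdot)=-\frac\zeta2dv$, and mass $b(\infty)$ at $\zeta=\infty$. Since $h+1$ is quadratic in $(a,b)$, the functions $h,w,N,I$ are averages over pairs $(\tau,\zeta)$, $(\tau',\zeta')$.

Consider one pair. By symmetry and scaling we may take $\zeta=1$ and $\zeta'=1/\vartheta$ with $0\le\vartheta\le1$. Let $3A=\tau+2+(\tau'+2)\vartheta$ and $3B=(\tau\tau'+2)\vartheta$. For $z<1$,
$$h=-Az+Bz^2,\quad w=\tfrac27Az-\tfrac2{11}Bz^2,\quad h+\tfrac72w=\tfrac4{11}Bz^2,\quad N=G\big(\tfrac{10}{11}Bz-\tfrac67A\big).$$
We have $\frac27\le w(1)\le\frac{20}{21}$. Indeed the lower bound amounts to
$$\tau-1+\vartheta\big(\tau'+2-\tfrac7{11}(\tau\tau'+2)\big)\ge0,$$
which holds in each of the four cases. For $z>1$ we have $h=-1$, and $w$ moves monotonically towards $\frac23$. Hence $h+\frac72w\ge0$ there too, and $N'\ge0$ by \eqref{i3}. This proves $I\ge0$.

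The function $N$ of a pair is nondecreasing, except for a jump at $z=\zeta$. This jump is present only if a factor with $\tau=3$ is cut off there. After averaging, $N'\ge-C|u'|$ to the left of $r_0$ and close to it. Since $u'=p/r^3$, the last claim follows.
\end{proof}

Integrating \eqref{i2} by parts gives, for an admissible solution,
\be\label{nu}
r\nu=Ib+\int_0^rI|b'|+\beta\int_0^rV\gamma.
\ee

\begin{lemma}[Transversal exit]\label{exit}
Assume \eqref{adm}, and that
\be\label{alt}
\text{either }\ \nu>0\text{ on }(0,r_0],\qquad\text{or }\ V(r_0)>0\text{ and }N'(r_0)>0.
\ee
If one of $q,-p,b,-\gamma$ vanishes at $r_0$, then one of them vanishes there with a negative derivative. Moreover, at $r_0$, the equality $p=0$ implies $q>0$ and $V>0$, and the equalities $q=b=\gamma=0$ cannot hold together.
\end{lemma}

\begin{proof}
All quantities are evaluated at $r_0$. By uniqueness for the linear system \eqref{ode}, $(q,p,b,\gamma)\ne0$.

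Suppose $p=0$. Then $\nu>0$, by \eqref{alt} and \eqref{i1}. Since $\Lambda p\ge0$, \eqref{i2} gives $Vq\ge(1-\beta)\nu>0$. Hence $q,V>0$, and \eqref{i1} gives $q\ge(1-\beta)b$.

It follows that $q=0$ implies $\Lambda q=p<0$. If $q>0$ and $b=0$, then $\Lambda b<0$. Assume now $q,b>0$.

If $p=\Lambda p=0$, then $r(Vq-(1-\beta)\nu)$ vanishes. By \eqref{alt} and Lemma \ref{conv}, $N'\ge0$, so the derivative of this function is
$$r^3N'\big(q-(1-\beta)b\big)+5Vq-\beta(1-\beta)V\gamma>0.$$
Thus $r^3p$ has a strict local minimum at $r_0$, contradicting \eqref{adm}. If $\gamma=\Lambda\gamma=0$, then $\nu=0$ and the second case of \eqref{alt} holds. So $(r\nu)'>0$ and $\gamma/r^2$ has a strict local minimum, again a contradiction.

Finally, $q=b=\gamma=0$ would give $0\le\Lambda\gamma=\nu=p<0$.
\end{proof}

\subsection{The limit $\beta=0$ and its perturbation}

\begin{lemma}[Limiting problem]\label{zero}
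Let $\beta=0$ and $(G,\omega)\in\cP$. Then $\nu>0$ as long as the solution is admissible. If it is admissible on $(0,\infty)$, then $\lambda>0$ and $b\to0$. In that case the form $\int|\nabla F|^2+(\lambda+N)|F|^2$ is nonnegative on even curl free fields $F\in H^1$, and its null space has dimension at most three.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{conv} and \eqref{nu}. Let the solution be globally admissible. Then $q>0$ by Lemma \ref{exit}. By \eqref{basic} and \eqref{nu}, $b\to b_\infty\in[0,1)$, $q\to0$, and $\nu$ is bounded. By \eqref{i2},
\be\label{super}
r^2\big(-\Delta+6r^{-2}+\lambda+N\big)q=\nu>0.
\ee

\step1 $\lambda\ge0$ and $b_\infty=0$. Sturm's theorem and \eqref{super} exclude $\lambda<0$. If $\lambda>0$, we integrate $Vb\le\nu-p$ over $[r,2r]$ against $ds/s$ and find $b=O(r^{-2})$. Suppose $\lambda=0$ and $b_\infty>0$. Then $I/r\to\frac43G(1-b_\infty^2)$, so $\liminf\nu>0$ by \eqref{nu}, while $Vq\to0$. Hence $(\Lambda^2+\Lambda-6)q\le-c<0$ for large $r$, which is incompatible with $q\to0$.

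\step2 Positivity. Let
$$\mathcal Q(\tilde q)=\int\big(\tilde q'^2+(6r^{-2}+\lambda+N)\tilde q^2\big)r^2dr-\iint I(\min(r,s))\,\tilde q(r)\tilde q(s)\frac{dr\,ds}{rs}.$$
Since $b=\int_r^\infty q\,ds/s$, formula \eqref{nu} reads $r\nu=\int I(\min(r,s))q(s)\,ds/s$. Hence \eqref{super} gives, for $f\in\mathcal C_c^\infty(0,\infty)$,
\be\label{gs}
\mathcal Q(fq)=\int q^2f'^2r^2dr+\frac12\iint I(\min(r,s))\big(f(r)-f(s)\big)^2q(r)q(s)\frac{dr\,ds}{rs}\ge0.
\ee
If $\lambda=0$, then $G\ge\frac72$ because $\omega\ge10$. Also $V\to-\frac23G$ and $I/r\to\frac43G$. Take $\tilde q=r^{-1/2}\zeta(K^{-1}\log r)$ with $0\ne\zeta\in\mathcal C_c^\infty(1,2)$. Then $K^{-1}\mathcal Q(\tilde q)\to(\frac{25}4-6G)\int\zeta^2<0$ as $K\to\infty$. Therefore $\lambda>0$.

\step3 The form on fields. The span of the dipole fields and its orthogonal complement are invariant under $\Delta$, radial multipliers and the Helmholtz projection. A curl free dipole field has components $\tilde b=\int_r^\infty\tilde q\,ds/s$ and $\tilde a=\tilde b-\tilde q$, with
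$$r^2(\tilde a^2+2\tilde b^2)=r^2\tilde q^2+(r^3\tilde b^2)'.$$
Integrating by parts, we see that the form equals $\frac{4\pi}3|c|^2\mathcal Q(\tilde q)$ on such a field. By \eqref{gs}, density and Fatou's lemma, it is nonnegative and vanishes only if $\tilde q$ is a multiple of $q$.

The Cartesian components of an even field in the complement contain only spherical harmonics of degree $\ge2$. There the form is positive, by \eqref{super} and the same substitution.
\end{proof}

\begin{lemma}[Small $\beta$]\label{small}
There is $\beta_0(\cP)>0$ such that for $\beta\le\beta_0$ and $(G,\omega)\in\cP$, \eqref{adm} implies \eqref{alt}. Moreover, globally admissible solutions have $\lambda>0$.
\end{lemma}

\begin{proof}
Fix $R$. On $(0,R]$, the last term of \eqref{nu} is $O_R(\beta)$. As long as $\nu\ge0$, Lemma \ref{conv} bounds the other two terms from below by a positive constant for $r\ge r_{\min}$. By continuity, the first case of \eqref{alt} holds if $r_0\le R$ and $\beta\le\beta_0(R)$. It remains to find $R$ such that the second case holds for $r_0\ge R$.

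The set of globally admissible parameters for $\beta=0$ is compact. On it $\lambda\ge2\lambda_0>0$, and $b\to0$ uniformly by Dini's theorem. Let $\eta>0$. By compactness there is $R_1$ such that, for small $\beta$, admissibility on $(0,R_1]$ implies $\lambda\ge\lambda_0$ and $b(R_1)\le\eta$. Enlarging $R_1$, we have $V>0$ on $[R_1,r_0]$ by \eqref{basic}.

On $[2R_1,r_0]$ we then have $b,q\lesssim\eta$. Since $V\gamma\le0$ beyond $R_1$, \eqref{nu} and \eqref{basic} give $\nu\le C\eta+C(R_1)/r$. The same upper bound follows for $-p$ from $(\Lambda+3)p\ge-(1-\beta)\nu$, and then for $-\gamma$ from \eqref{i1}. Hence $a,b,\Lambda a,\Lambda b=O(\eta)$ for $r\ge R(\eta)$. By \eqref{i3} and $w\le\frac23$, we conclude that $r^3N'\ge G(\frac43-C\eta^2)>0$ for small $\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{profile}}

\step1 Labels. Let $\beta\le\beta_0$ and let $r_e$ be the maximal radius of admissibility. If $r_e<\infty$, we give the parameter $(G,\omega)$
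$$\text{label 1 if }\gamma(r_e)=0,\qquad\text{label 2 if }q(r_e)=0,\qquad\text{label 3 if }b(r_e)p(r_e)=0.$$
On the edge $\omega=10$ we have $\gamma_1=0$ and $r_e=0$, and we give only label 1.

By Lemmas \ref{exit} and \ref{small}, no parameter has all three labels. Moreover, if $r_e<\infty$ at $(\beta,G,\omega)$, then all nearby triples have $r_e<\infty$ and carry no new label. Near $\omega=10$ this last fact follows from $\nu>0$ on $(0,r_{\min}]$.

\step2 Choice of $\cP$. By continuity it suffices to examine the edges for $\beta=0$.

\noindent\underline{Edge $\omega=\omega_1$}. An admissible solution has $1-z\le b\le1$ and $1-3z\le a\le1$. With $|a|\le2$ this gives $|h|\lesssim z$, so $|N|\le C$ for all $G<33$. For $\omega_1$ large, $\lambda+N\le-\omega_1/2$. Sturm's theorem and \eqref{super} then force $r_e<1$. So $b(r_e)>0$ and $V(r_e)<0$, and label 3 is absent by Lemma \ref{exit}.

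\noindent\underline{Edge $G=G_1$}. As $G\uparrow33$, \eqref{k} gives $k\to+\infty$, uniformly for $\omega\in[10,\omega_1]$. By \eqref{maj}, for $z\le1/k$,
$$q=2z-4kz^2\big(1+O(k^{-\frac12})\big),\qquad p=-8kz^2\big(1+O(k^{-\frac12})\big),\qquad b=1+O(k^{-1}).$$
For $G_1$ close to $33$ we get $r_e^2<1/k$, and label 3 is absent.

\noindent\underline{Edge $G=G_0$}. For $G=0$ the solution is explicit in terms of spherical Bessel functions of $x=\sqrt\omega\,r$:
$$\gamma=\gamma_1r^2,\qquad q=\frac{30}\omega j_2(x),\qquad b=1-\frac{10}\omega+\frac{30}\omega\frac{j_1(x)}x.$$
The function $j_1$ changes sign before $j_2$ does. So there is $\omega_*\in(10,\omega_1)$ such that, for $\omega\le\omega_*$, $b$ becomes negative while $q/r^2>0$. For $\omega\ge\omega_*$, $q$ becomes negative while $\gamma/r^2<0$. These facts persist for small $G_0$. Hence label 2 is absent for $\omega\le\omega_*$, and label 1 is absent for $\omega\ge\omega_*$.

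\step3 Topological argument. We have divided $\pa\cP$ into three consecutive arcs, each of which misses a different label. The Knaster--Kuratowski--Mazurkiewicz lemma states that if three closed sets cover a triangle, and the $i$-th set misses the $i$-th side, then the three sets have a common point. If $r_e$ were finite on all of $\cP$, this would contradict step 1. So for every small $\beta>0$ there is a globally admissible solution, and it has $\lambda>0$.

The corresponding field $\Phi c=bc-r^{-2}q\,(c\cdot y)y$ is smooth and bounded. It satisfies $\Phi c=-(\cL+\lambda)^{-1}(N\Phi c)$ with $|N|\lesssim r^{-2}$. The kernel of $(\cL+\lambda)^{-1}$ is integrable and decays rapidly. By iteration $\Phi c$ decays faster than any power, and so do its derivatives by \eqref{ode}. Then \eqref{odeN} gives $N\in S^{-2}$.

We multiply $\Phi$ by a constant to make it an isometry. By \eqref{Neq}, the profile equation holds for some $\mm>0$. The rescaling $(\Phi,N,\lambda)\mapsto(s^{3/2}\Phi(s\cdot),s^2N(s\cdot),s^2\lambda)$ replaces $\mm$ by $s^{-3}\mm$, so every mass is attained.

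\step4 Spectral property. We return to the normalization $q_1=2$. If the property fails along a sequence $\beta_j\to0$, then the form
$$\int|\nabla F|^2+(\alpha_j-1)|\curl F|^2+(\lambda_j+N_j)|F|^2$$
is nonpositive on a four dimensional space of even fields. Along a subsequence, the profiles converge to a globally admissible solution for $\beta=0$, with $N_j\to N$ uniformly and $\lambda_j\to\lambda>0$.

Take $H^1$ orthonormal bases of these spaces and pass to weak limits. A unit vector of such a space satisfies $\int|N_j||F|^2\ge c>0$ and $\|\curl F\|_{L^2}^2\lesssim\beta_j$. Since the $N_j$ decay uniformly, the limits are linearly independent and curl free. The limiting form is nonpositive on their span. This contradicts Lemma \ref{zero}. \qed

\section{The rotating polarization}\label{s4}

In a frame rotating at speed $\Omega$, with a phase turning at speed $\mu'$, the system \eqref{fast} on $\CC^3\times\mathbb S\times\mathbb S$ becomes
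\be\label{rot}
\dot c=-\Omega\cR c-i(M+\mu')c,\qquad\dot M=-\Omega\cR M+P,\qquad\dot P=-\Omega\cR P-\kappa Q(c).
\ee
Let $\cJ S=(-\cR^2)^{-1}S^\sharp$ and $B=M^\circ+\mu'={\rm diag}(B_\perp,B_\perp,B_3)$. The stationary points are given by $Q_{33}(c)=0$, $M^\sharp=\kappa\Omega^{-2}\cJ Q(c)$, $P=\Omega\cR M$ and
$$\mathfrak f:=\big(B+\kappa\Omega^{-2}\cJ Q(c)-i\Omega\cR\big)c=0.$$
Note that $\Re\la\mathfrak f,ic\ra=\Re\la\mathfrak f,\cR c\ra=0$ for all $(c,\Omega,B)$.

Let $e_\pm=(e_1\pm ie_2)/\sqrt2$, so that $i\cR e_\pm=\pm e_\pm$. We fix the two symmetries by the gauge
\be\label{gauge}
c=c_+e_++c_-e_-+c_3e_3,\qquad c_+,c_3>0,\quad c_-\in\CC.
\ee
For $v\in\CC^3$ let $[v]=(\Re\la v,e_+\ra,\Re\la v,e_3\ra,\la v,e_-\ra)\in\RR^4$. In this gauge,
\be\label{four}
[v]=0\ \text{ and }\ \Re\la v,ic\ra=\Re\la v,\cR c\ra=0\quad\Longrightarrow\quad v=0.
\ee
We consider the following map of seven real variables, whose last component is the angular momentum:
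$$\mathfrak F(c,\Omega,B)=\Big([\mathfrak f],\ |c|^2,\ Q_{33}(c),\ \la i\cR c,c\ra+\kappa\Omega^{-3}|\cR\cJ Q(c)|^2\Big)\in\RR^7.$$

Given a stationary point $(c_0,M_*,P_*)$ with parameters $\Omega_0,\mu'$, let $K_*=M_*+\mu'$. The linearization of \eqref{rot} is
\be\label{A}
\cA\begin{pmatrix}\delta\\M\\P\end{pmatrix}=\begin{pmatrix}-\Omega_0\cR\delta-i(K_*\delta+Mc_0)\\-\Omega_0\cR M+P\\-\Omega_0\cR P-\kappa Q'(c_0)\delta\end{pmatrix}.
\ee
It vanishes on the plane $\cV$ spanned by $Y_1=(ic_0,0,0)$ and $Y_2=(\cR c_0,\cR M_*,\cR P_*)$.

\begin{proposition}[Rotating state]\label{state}
For $\Omega_0$ large enough, \eqref{rot} has a stationary point with $|c_0|^2=\mm$ such that:

\noindent{\em 1. Non degeneracy}: $d\mathfrak F(c_0,\Omega_0,B_0)$ is invertible.

\noindent{\em 2. Spectrum}: there are real linear forms $\ell_1,\ell_2$ such that $\hat\cA=\cA-\ell_1Y_1-\ell_2Y_2$ is diagonalizable over $\CC$. Moreover $\Re\la\delta,c_0\ra=0$ on the range of $\hat\cA$.
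\end{proposition}

\begin{proof}
By rescaling we may assume $\Omega_0=1$ and $|c_0|^2=3$. This replaces $\kappa$ by $\kappa\mm/(3\Omega_0^3)$, so we treat $\kappa$ as small.

\step1 Existence. Impose $|c|^2=3$ and $Q_{33}=0$, that is $c_3=1$ and $c_+^2=2-|c_-|^2$. The equation $[\mathfrak f/\Omega]=0$ involves only $c_-$, $B/\Omega$ and $\kappa'=\kappa\Omega^{-3}$. For $\kappa'=0$ and $\Omega=1$ it reads
$$(B_\perp-1)c_+=0,\qquad B_3=0,\qquad(B_\perp+1)c_-=0.$$
The solution $c_-=0$, $B={\rm diag}(1,1,0)$ is nondegenerate, so it continues analytically in $\kappa'$. By \eqref{four}, $\mathfrak f=0$ on this branch. Along it, the angular momentum equals $2+2\kappa'+O(\kappa'^2)$, whose derivative in $\Omega$ is nonzero for small $\kappa>0$. This proves the first claim.

\step2 Clusters. It suffices to show that $\cA$ is diagonalizable on the quotient by $\cV$. We then take for $\hat\cA$ the composition of $\cA$ with a projection along $\cV$. The last claim follows from the conservation of $|c|^2$.

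For $\kappa=0$, \eqref{A} is block triangular. Its eigenvalues are $0$, $\pm i$ and $\pm2i$, with multiplicities $6$, $2$ and $3$. We examine each cluster for small $\kappa>0$. The system \eqref{fast} is Hamiltonian, with energy $\la Mc,c\ra+|P|^2/(2\kappa)$. If $\cR_e$ generates the rotations about $e$, it conserves
$$J_e=\la i\cR_ec,c\ra+\kappa^{-1}\cR_eM:P.$$

\noindent\underline{Near $0$}. The forms $d|c|^2$ and $dJ_{e_3}$ are independent. They vanish on $\cV$ and on the range of $\cA$. Let $Y$ lie in their common kernel, with $\cA Y=a_1Y_1+a_2Y_2$. Then $Y$ solves the linearized stationary equations, with variations $a_1$ of $\mu'$ and $a_2$ of $\Omega$. Modulo $\cV$ it respects \eqref{gauge}, and so it gives an element of $\ker d\mathfrak F$. Hence $Y\in\cV$.

On the quotient, $0$ is therefore semisimple of multiplicity two. The other two eigenvalues of the cluster are nonzero. They are opposite because $\cA$ is Hamiltonian, and hence they are simple.

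\noindent\underline{Near $\pm i$}. The vectors $(\cR_ec_0,\cR_eM_*,\cR_eP_*)$ with $e\perp e_3$ span an invariant plane, with eigenvalues $\pm i$. The common kernel of $dJ_{e_1}$ and $dJ_{e_2}$ is invariant. It is a complement of this plane, because $J_{e_3}\ne0$. This complement carries a single eigenvalue of each of the two clusters, so there is no Jordan block.

\noindent\underline{Near $\pm2i$}. For $\kappa=0$, the spectral subspace consists of the triples with $\delta=\zeta e_-$ and $M,P\in\ker(\cR^2+4)$. Let $m=\la Me_+,e_-\ra$ and $\pi=\la Pe_+,e_-\ra$. On this subspace the flow is
$$\dot\zeta=-2i\zeta-i\sqrt2\,m,\qquad\dot m=-2im+\pi,\qquad\dot\pi=-2i\pi.$$
This is a single Jordan block. Its right eigenvector is the $\zeta$ direction, and its left eigenvector is the form $\pi$. At first order in $\kappa$, the entry of $\cA$ joining them is given by
$$-\kappa\la(Q'(c_0)\delta)e_+,e_-\ra=-\sqrt2\,\kappa\zeta.$$
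The perturbed eigenvalues thus satisfy $(\sigma+2i)^3=2i\kappa+o(\kappa)$, see \cite{MBO}, and are simple.
\end{proof}

We fix such a state from now on.

\section{The approximate solution}\label{s5}

Let $N'=N-N_P+\mu-\lambda$.

\begin{proposition}[Approximate solution]\label{app}
On some interval $(0,t_*]$ there exist smooth $U$, $N=N^\circ+\Delta\chi$, $\mu$, $\Omega$ which solve \eqref{W0} exactly, and \eqref{S}, \eqref{W1} up to errors $\OS(\ep^K)$ for all $K$. They satisfy
\be\label{exp}
\left|\begin{array}{l}
U=\Phi c_0+\OS(\ep),\quad\Pi U=\OS(\ep^{\frac32}),\quad\chi=-\ep^2\kappa^{-1}\rho_{M_*^\sharp}+\OS(\ep^3),\\
\Omega=\Omega_0+O(\ep),\quad\mu=\lambda+O(\ep^{\frac32}),\quad M[N']=\ep^2K_*+O(\ep^3),
\end{array}\right.
\ee
and these bounds are stable under $D$. Multiplication by $N'$ maps $\OS(1)$ to $\OS(\ep^{3/2})$, and
\be\label{glob}
\|N'\|_{L^\infty}\to0\ \text{ as }t\to0,\qquad\|\cD N'\|_{L^\infty}\lesssim1.
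\ee
The functions $(E_a,n_a)$ given by \eqref{ren} are Schwartz in $x$, and each of their derivatives is bounded by a power of $1/t$.
\end{proposition}

\subsection{The linearized front operator}
For real axisymmetric $m$, let
$$\cG m=-2\Big(\Re\,\overline{\Phi c_0}\cdot H^{-1}\Pi(m\Phi c_0)\Big)^\circ,$$
and extend $\cG$ by complex linearity. For $z\in\CC$, let
$$T(z)=\big(z-\tfrac73-\tfrac23\Lambda\big)\big(z-\tfrac43-\tfrac23\Lambda\big)-\Delta\cG.$$
We write $\ell=\log t$, and $X[\ell]$ for the polynomials in $\ell$ with coefficients in $X$.

\begin{lemma}[Solvability]\label{solv}
Let $j\ge2$, let $g\in S^{j/6}[\ell]$ be real and axisymmetric, and let $s\in\RR[\ell]$. Then there are a real axisymmetric $m\in S^{j/6}[\ell]$ and $f\in\RR[\ell]$ such that
$$T\big(\tfrac j9+\pa_\ell\big)m=f\Delta\rho_{S_0}+g,\qquad\la m,\rho_{S_0}\ra=s.$$
\end{lemma}

\begin{proof}
We work with even axisymmetric functions. For large $k$, let $X^k$ be the space with norm $\|\nabla^km\|_{L^2}+\|m\|_{L^2(|y|\le1)}$. Its elements grow at most polynomially.

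\step1 The dilation part. Write $m=\sum_{i\le k-2}m_i+\tilde m$, where the $m_i$ are the homogeneous Taylor polynomials of $m$ at $0$. By Morrey's inequality, $\|\tilde m(\sigma\cdot)\|_{X^k}\lesssim\sigma^{k-3/2}\|m\|_{X^k}$ for $\sigma\le1$. Hence
$$(\Lambda+a)^{-1}m=\sum_i\frac{m_i}{a+i}+\int_0^1\sigma^{a-1}\tilde m(\sigma\cdot)\,d\sigma$$
is meromorphic for $\Re a>\frac32-k$, with residues of finite rank, and
$$\|\nabla^k(\Lambda+a)^{-1}m\|_{L^2}\le\frac{\|\nabla^km\|_{L^2}}{k-\frac32+\Re a}.$$
Let $\Sigma(z)=\frac94(\Lambda+\frac72-\frac32z)^{-1}(\Lambda+2-\frac32z)^{-1}$. As $z\to-\infty$, the operators $z^2\Sigma(z)$ are bounded on $X^k$ and tend strongly to the identity.

\step2 Fredholm property. Since the profile is smooth, $\Delta\cG$ maps $X^k$ to $H^k$ for every $k$. In $\nabla^k\Delta\cG m$, the terms where a derivative falls on $\Phi c_0$ are compact. So is the error made in replacing $H^{-1}\Pi$ by $(\cL+\lambda)^{-1}$. The remaining term is bounded by $C_0\|\nabla^km\|_{L^2}$, with $C_0$ {\em independent of $k$}.

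Hence $\Delta\cG\Sigma(z)$ has essential norm at most $\frac12$ on $H^k$ for $\Re z<\frac23k-C_1$. Its norm tends to zero as $z\to-\infty$. We now use the meromorphic Fredholm theorem \cite{GS}: on a connected domain, a meromorphic family of Fredholm operators with finite rank principal parts, which is invertible at one point, has a meromorphic inverse. We obtain a meromorphic right inverse of $T(z)$ on $X^k$:
$$T(z)^{-1}=\Sigma+\Sigma(1-\Delta\cG\Sigma)^{-1}\Delta\cG\Sigma.$$
Its action on a symbol does not depend on the large integer $k$, by analytic continuation from $z\ll0$.

\step3 Conclusion. As $z\to-\infty$, \eqref{alg} gives
$$z^2\la T(z)^{-1}\Delta\rho_{S_0},\rho_{S_0}\ra\to-\kappa|S_0|^2\ne0.$$
So for data $(g,s)$ independent of $\ell$, the problem with $T(z)$ has a solution $(m,f)(z)$ meromorphic in $z$. For the data $\ell^i(g,s)$, we take the real part of
$$i!\,\mathop{\rm Res}_{z=j/9}\ e^{(z-j/9)\ell}\,(z-j/9)^{-i-1}(m,f)(z).$$
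The coefficients of $m$ lie in $X^k$ for all large $k$, so $\Delta\cG m$ has Schwartz coefficients. By descending induction on the power of $\ell$, each coefficient $m'$ of $m$ satisfies $(\Lambda+\frac72-\frac j6)(\Lambda+2-\frac j6)m'\in S^{j/6}$. Integrating along rays from $|y|=1$ gives $m'\in S^{j/6}$.
\end{proof}

\subsection{Proof of Proposition \ref{app}}

\step1 Formal problem. We use series in $\ep$ whose coefficients are polynomials in $\ell$; an index denotes the power of $\ep$. We look for $U=\Phi c+Z$, with $c$ in the gauge \eqref{gauge} and $Z=\Pi Z$. The series $Z$, $\chi$, $N^\circ-N_P$ and $\mu-\lambda$ start at order two. The coefficients of $Z$ and $\chi$ are Schwartz, and $N_j^\circ\in S^{j/6}[\ell]$. We write
$$M[N^\circ-N_P]+\mu-\lambda=\sum_{k\ge0}\ep^{k+2}B_k.$$
Instead of \eqref{S}, we first solve
\be\label{red}
\Pi\mathfrak S=0,\qquad[\Phi^*\mathfrak S]=0,\qquad\|U\|_{L^2}^2=\mm,\qquad J={\rm const},
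\ee
together with \eqref{W0} and \eqref{W1}, where
$$J=\la i\cR U,U\ra+\ep^{-3}\la\nabla\cR\chi,\nabla\cD\chi\ra.$$
We add an unknown series $f$, starting at order two, and the equation $Q_{33}(c)=f$. In \eqref{W0} we may then substitute
$$(|U|^2)^\circ=(\mm-\|Z\|_{L^2}^2)\rho_0+f\rho_{S_0}+\big(2\Re\,\overline{\Phi c}\cdot Z+|Z|^2\big)^\circ.$$
At orders $0$ and $1$, \eqref{W0} reduces to the profile equation.

\step2 Induction. Let $k\ge0$. Assume that $(c,\Omega,B)_j$ is known for $j<k$, and that $(N^\circ,f,\mu,Z,\chi)_j$ is known for $j<k+2$.

The order $k$ of \eqref{W1} determines $\Omega_0^2\cR^2\chi_{k+2}$. It gives $\chi_2=-\Omega_0^{-2}\rho_{\cJ Q(c_0)}$. For $k\ge1$, it shows that up to known terms $\chi_{k+2}$ is the differential of $-\Omega^{-2}\rho_{\cJ Q(c)}$ applied to $(c_k,\Omega_k)$.

Consider next the order $k+2$ of $[\Phi^*\mathfrak S]=0$, and the order $k$ of the equations for the mass, $Q_{33}$ and $J$. For $k=0$ they hold by \eqref{alg} and Proposition \ref{state}. For $k\ge1$ they read
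$$d\mathfrak F\,(c_k,\Omega_k,B_k)=\text{known terms},$$
and so they determine $(c_k,\Omega_k,B_k)$.

The order $k+2$ of $\Pi\mathfrak S=0$ gives $Z_{k+2}=-H^{-1}\Pi(N^\circ_{k+2}\Phi c_0)$ up to a known Schwartz term. The order $k+2$ of \eqref{W0} then becomes the equation of Lemma \ref{solv} for $(N^\circ_{k+2},f_{k+2})$. We solve it with $s=B_k:S_0$. Finally we choose $\mu_{k+2}$ to match the trace of $B_k$. This closes the induction.

The known terms in the finite dimensional problem for $k=1$ involve only $c_0$, $\Omega_0$, $B_0$ and $\chi_2$. Hence $c_1$, $\Omega_1$, $B_1$, $\chi_2$ and $\chi_3$ contain no logarithm. This gives \eqref{exp}, where the exponent $\frac32$ absorbs the logarithms at order two.

\step3 The two remaining equations. Since the mass is constant, $\Re\la\mathfrak S,iU\ra=0$. Next,
$$2\Re\la\mathfrak S,\cR U\ra=\ep^3D\la i\cR U,U\ra+\la N,\cR|U|^2\ra.$$
Let $\cD'=\cD-\frac13$, so that $\cD'-D$ is skew adjoint on $\dot H^1$. Let $j_*=\la\nabla\cR\chi,\nabla\cD\chi\ra$. By \eqref{W1},
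$$\la N,\cR|U|^2\ra=\big\la\nabla\cR\chi,\nabla\big(\cD'^2-\tfrac13\cD'-\tfrac29\big)\chi\big\ra=Dj_*-\tfrac13j_*.$$
Therefore $2\Re\la\mathfrak S,\cR U\ra=\ep^3DJ=0$. By \eqref{red} and \eqref{four}, $\mathfrak S=0$ as a formal series.

\step4 Summation. We sum $U,\chi,\mu,\Omega$ by Borel's lemma. In the region $|y|\le2\ep^{-3}$, that is $|x|\le2t^{1/3}$, we have $\ep^jN_j^\circ=O(\ep^{j/3})$ with all derivatives. So we can sum $N^\circ$ there too. Let $n^\flat$ be the result in the original variables, and let $g=\Delta(|E_a|^2)^\circ$. The error $(\pa_t^2-\Delta)n^\flat-g$ is flat in this region.

We cut this error off outside $|x|\le t^{1/3}$ and solve the wave equation with this source and zero data at $t=0$. Subtracting the resulting flat function, we may assume that $(\pa_t^2-\Delta)n^\flat=g$ for $|x|\le t^{1/3}$.

Let now $n_a^\circ$ solve this equation on $(0,t_*]\times\RR^3$, with compactly supported axisymmetric data at $t_*$ equal to those of $n^\flat$ for $|x|\le t_*^{1/3}$. For small $t_*$ the function $t^{1/3}-t$ is increasing, so finite speed of propagation gives $n_a^\circ=n^\flat$ for $|x|\le t^{1/3}$. By energy estimates, each derivative of $n_a^\circ$ is bounded by a power of $1/t$. Schwartz functions of $y$ are flat outside this region. The claims on the errors and on multiplication by $N'$ follow.

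Finally, $|g|+t^{2/3}|\nabla g|\lesssim t^{-10/3}(1+t^{-2/3}|x|)^{-4}$. Since $t\le t^{2/3}$, Kirchhoff's formula yields
$$|n_a^\circ|\lesssim1+(|x|+t^{\frac23})^{-2},\qquad|\pa_tn_a^\circ|\lesssim t^{-\frac73}.$$
Together with the locally uniform convergence $N\to N_P$, this gives \eqref{glob}. \qed

\section{Linear theory}\label{s6}

For an even field $u$ and a real odd field $\xi$, we consider
\be\label{lin}
\left|\begin{array}{l}
i\pa_tu-(\cL+n_a)u-E_a\dv\xi=F_1\\
\pa_t^2\xi-\Delta\xi-2\nabla\Re(\bar E_a\cdot u)=F_2.
\end{array}\right.
\ee
With $X=(u,\xi)$ and $F=(F_1,F_2)$, let
\begin{align*}
\|X\|_k&=\|u\|_{H^{k+1}}+\|\pa_tu\|_{H^{k-1}}+\|\xi\|_{H^{k+1}}+\|\pa_t\xi\|_{H^k},\\
|F|_k&=\|F_1\|_{H^{k-1}}+\|\pa_tF_1\|_{H^{k-1}}+\|F_2\|_{H^k}.
\end{align*}
Away from $t=0$, the Cauchy problem is well posed in $\cap_kH^k$. Indeed, in the unknown $u+(\cL+1)^{-1}(E_a\dv\xi)$ the coupling terms are bounded.

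Let $\sigma_0>0$ be a lower bound for the positive real parts of the eigenvalues of $\hat\cA$. We call $\omega>0$ a {\em $K$-weight} on $(0,t_0]$ if
$$K\le D\log\omega\le\sigma_0\ep^{-1}-K.$$
For $t_0$ small, $t^K$ is a $K$-weight. Moreover, for every $K'>K$ there is a $K$-weight on the same interval which is comparable to $t^{K'}$.

\begin{proposition}[Right inverse]\label{inv}
There is $C_*$ such that the following holds for $K$ large and $t_0\le t_0(K)$. There is a linear map $\mathbf S$ which sends a flat $F$ on $(0,t_0]$ to a flat solution $X$ of \eqref{lin}. For every $K$-weight $\omega$,
\be\label{low}
\sup_{(0,t_0]}\frac{t^{C_*}\|X\|_2}\omega\lesssim\sup_{(0,t_0]}\frac{|F|_2}\omega,
\ee
with a constant independent of $\omega$ and $t_0$.
\end{proposition}

\subsection{Control of high Sobolev norms}

\begin{lemma}[Gain of one derivative]\label{high}
For $k\ge1$, smooth solutions of \eqref{lin} on $[t_1,t]$ satisfy
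\be\label{hi}
\sup_{[t_1,t]}\|X\|_k\lesssim_kt_1^{-C_k}\|X(t_1)\|_k+|F(t_1)|_k+\sup_{s\in[t_1,t]}s^{-C_k}\|X(s)\|_{k-1}+\int_{t_1}^t|F|_k\,ds.
\ee
For flat solutions we may take $t_1=0$ and drop the first two terms.
\end{lemma}

\begin{proof}
For $|\gamma|=k$, the pair $(u',\xi')=\pa^\gamma X$ solves \eqref{lin} with a source satisfying $|F'|_0\lesssim|F|_k+t^{-C}\|X\|_{k-1}$. Let
$$e_\gamma=\la(\cL+n_a)u',u'\ra+2\Re\la E_a\dv\xi'+F_1',u'\ra+\tfrac12\|\pa_t\xi'\|_{L^2}^2+\tfrac12\|\nabla\xi'\|_{L^2}^2.$$
The terms containing $\dv\pa_t\xi'$ cancel, and
$$\pa_te_\gamma=\la\pa_tn_au',u'\ra+2\Re\la\pa_tE_a\dv\xi'+\pa_tF_1',u'\ra+\la F_2',\pa_t\xi'\ra.$$
Since $\|u'\|_{L^2}\le\|X\|_{k-1}$, this is $O\big((t^{-C}\|X\|_{k-1}+|F|_k)\|X\|_k\big)$. Using the equation to bound $\pa_tu$, we also have
$$\|X\|_k^2\lesssim\sum_\gamma e_\gamma+t^{-C}\|X\|_{k-1}^2+C\|F_1\|_{H^{k-1}}^2.$$
We integrate in time, and bound $F_1$ by integrating $\pa_tF_1$.
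\end{proof}

\subsection{Separation of the fast variables}
We renormalize as in \eqref{ren}:
$$u=t^{-1}e^{i\theta}R_\varphi\tilde V,\qquad\xi=t^{-\frac23}R_\varphi\tilde\Xi,\qquad\pa_t\xi=t^{-\frac53}R_\varphi\tilde\Upsilon.$$
The sources, renormalized and multiplied by any of the powers of $\ep$ met below, are bounded by $\mathcal F=t^{-C}|F|_0$ for a fixed $C$.

\step1 Adapted frame. Let
$$H_t=H+N',\qquad\psi=-H^{-1}\Pi N'\Phi,\qquad W=\exp(\psi\Phi^*-\Phi\psi^*).$$
The operator $W$ is real and unitary. Since $\cR N'=\cR\Delta\chi=\OS(\ep^2)$,
$$W-1=\OS(\ep^{\frac32}),\qquad[\cR,W]=\OS(\ep^2),\qquad[\cD,W]=\OS(\ep).$$
The commutator $[H,\psi\Phi^*-\Phi\psi^*]$ cancels the off diagonal blocks of $N'$. Hence
\be\label{block}
W^*H_tW=\Phi M[N']\Phi^*+L+\OS(\ep^3),\qquad L=\Pi H_t\Pi.
\ee
Projecting \eqref{S} gives $\Pi U=\psi\Phi^*U+\OS(\ep^3)$. So, with $c:=\Phi^*W^*U=c_0+O(\ep)$,
\be\label{WU}
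W^*U=\Phi c+\OS(\ep^3),\qquad W^*\cR U=\Phi\cR c+\OS(\ep^2).
\ee

For $S\in\mathbb S$, let $\Gamma S=-\nabla\sum_{j,k}S_{jk}(W\Phi e_j)\cdot(W\Phi e_k)$. Then
$$\Gamma S=-\nabla\rho_S+\OS(\ep^{\frac32}),\qquad\Gamma^*\Gamma=\kappa+O(\ep^{\frac32}),\qquad[\cR,\Gamma]=\OS(\ep^2).$$
On finite dimensional spaces we let $\cD=D+\ep^{-1}\Omega\cR$. The last bound shows that the first two commutators of $\cD$ with $\Gamma$, or with $\Gamma^*$, are $\OS(1)$.

\step2 Modulation. Up to flat errors, the homogeneous system has the two solutions $(iU,0,0)$ and $(\cR U,\Xi^r,\Upsilon^r)$, where
\be\label{rotsol}
\left|\begin{array}{l}
\Xi^r=\nabla\cR\chi=\ep^2\kappa^{-1}\Gamma\cR M_*+\OS(\ep^3)\\
\Upsilon^r=(\cD-\frac23)\Xi^r=\ep\kappa^{-1}\Gamma\cR P_*+\OS(\ep^2).
\end{array}\right.
\ee
We write
$$(\tilde V,\tilde\Xi,\tilde\Upsilon)=(V,\Xi,\Upsilon)+p_1(iU,0,0)+p_2(\cR U,\Xi^r,\Upsilon^r),\qquad m=\dv\Xi.$$
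Up to $p_1,p_2$ times flat functions, the system becomes
\be\label{mod}
\left|\begin{array}{l}
i\ep^3(\cD-1)V=H_tV+(m+\ep^3Dp_1)U-i\ep^3(Dp_2)\cR U+\hat F_1\\
(\cD-\frac23)\Xi=\Upsilon-(Dp_2)\Xi^r\\
(\cD-\frac53)\Upsilon=\ep^6\Delta\Xi+2\nabla\Re(\bar U\cdot V)-(Dp_2)\Upsilon^r+\hat F_2.
\end{array}\right.
\ee
Decompose $V=W(\Phi\delta+Z)$ with $Z=\Pi Z$, and define
$$M=\Gamma^*\Xi,\qquad P=\Gamma^*\big(\Upsilon+\tfrac23\Xi\big)+[\cD,\Gamma^*]\Xi,\qquad\eta=\Re\la V,U\ra.$$
Then $\Phi^*W^*mW\Phi=M+\tau$ for a real number $\tau=O(\|\Xi\|_{L^2})$. The {\em fast variables} are
$$Y=(\ep\delta,\ \ep^{-1}M,\ P).$$
We determine $p_1,p_2$ by the linear differential equations
\be\label{p}
\ep^3Dp_1=-\tau+\ep\,\ell_1(Y),\qquad\ep^2Dp_2=\ell_2(Y).
\ee
The size of the solution is measured by
$$\cN=|Y|+|\eta|+\|Z\|_{H^1}+\|\Xi\|_{L^2}+\|\Upsilon\|_{L^2}+\ep^3\|\nabla\Xi\|_{L^2}+\ep^3|p_1|+\ep^2|p_2|.$$

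\begin{lemma}[Bounded coupling]\label{key}
For small $t$, smooth solutions satisfy
\be\label{Yeq}
DY=\ep^{-1}\hat\cA Y+O(\cN+\mathcal F).
\ee
Moreover there is an energy $\cE\ge0$ such that
\be\label{Eeq}
\cE^{\frac12}\lesssim\cN+\mathcal F,\qquad\cN\lesssim|Y|+\cE^{\frac12}+\mathcal F,\qquad|D\cE|\lesssim\cE^{\frac12}(\cN+\mathcal F).
\ee
\end{lemma}

\begin{proof}
We write $\mathcal O$ for $O(\cN+\mathcal F)$, with an index for the norm used. By \eqref{p}, $\ep^3Dp_1$ and $\ep^2Dp_2$ are $\mathcal O$. Hence $\cD\Xi=\mathcal O_{L^2}$ and $\cD m=\mathcal O_{H^{-1}}$.

\step1 Polarization. We apply $\Phi^*W^*$ to the first equation of \eqref{mod} and use \eqref{block}, \eqref{WU}. Since $|\delta|\le\ep^{-1}\cN$,
$$i\ep^3\cD\delta=M[N']\delta+(M+\tau+\ep^3Dp_1)c-i\ep^3(Dp_2)\cR c+\ep^2\mathcal O.$$
We insert \eqref{p} and \eqref{exp}, and use $|M|\le\ep\cN$. This gives
$$\cD(\ep\delta)=-\ep^{-1}\Big[iK_*\ep\delta+i\ep^{-1}Mc_0+\ell_1(Y)ic_0+\ell_2(Y)\cR c_0\Big]+\mathcal O.$$

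\step2 Quadrupole. By the definition of $P$, we have $\cD M=P-(Dp_2)\Gamma^*\Xi^r$. By \eqref{rotsol},
$$\cD(\ep^{-1}M)=\ep^{-1}\big[P-\ell_2(Y)\cR M_*\big]+\mathcal O.$$
Next, \eqref{WU} gives $\Re\la\delta,c\ra=\eta+O(\ep^3\cN)$. So the trace part of $\Re(\delta c^*)$ is $\mathcal O$, and
$$2\nabla\Re(\bar U\cdot V)=-\Gamma Q'(c_0)\delta+\mathcal O_{L^2}.$$
Let $\Theta=\kappa Q'(c_0)\ep\delta+\ell_2(Y)\cR P_*$. We obtain
\be\label{Ups}
\cD\Upsilon=\ep^6\Delta\Xi-(\ep\kappa)^{-1}\Gamma\Theta+\mathcal O_{L^2},\qquad\cD P=\Gamma^*\cD\Upsilon+\mathcal O=-\ep^{-1}\Theta+\mathcal O.
\ee
Since $\Omega=\Omega_0+O(\ep)$, steps 1 and 2 prove \eqref{Yeq}.

\step3 Acoustic part and mass. Let $\Upsilon_\perp=\Upsilon-\kappa^{-1}\Gamma P$. The large terms in \eqref{Ups} cancel, and
\be\label{ac}
\cD\Upsilon_\perp=\ep^6\Delta\Xi+\mathcal O_{L^2},\qquad(\cD-\tfrac23)\Xi=\Upsilon_\perp+\mathcal O_{H^1}.
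\ee
In $D\eta$, the terms containing $H_t$ cancel by \eqref{S}. Also $\Im\la mU,U\ra=0$ and $\Re\la\cR U,U\ra=0$. Hence $D\eta=\mathcal O$.

\step4 Normal form. Let $\cD_\Pi=\Pi(\cD-1)\Pi$. We apply $\Pi W^*$ to the first equation of \eqref{mod}. Since $\Pi$ commutes with $\cR$, \eqref{block} and \eqref{WU} give
$$i\ep^3\cD_\Pi Z=LZ+f+\ep^3\mathcal O_{H^1},\qquad f=\Pi W^*(mU+\hat F_1)+\ep^3\mathcal K\delta,$$
with $\mathcal K=\Pi\mathcal K=\OS(1)$. By step 1, $\ep^3\cD_\Pi(\mathcal K\delta)=\mathcal O_{H^{-1}}$. The only large term in $\cD_\Pi f$ comes from $\cD U=\ep^{-1}\Omega\cR U+\OS(1)$. So, with $g=\Omega\,\Pi W^*(m\cR U)$,
$$f,\quad g,\quad\cD_\Pi f-\ep^{-1}g,\quad\ep\cD_\Pi g\qquad\text{are all }\ \mathcal O_{H^{-1}}.$$
By \eqref{glob}, $L$ is uniformly $H^1$ coercive on ${\rm Ran}\,\Pi$, and $[\cD_\Pi,L]$ is bounded from $H^1$ to $H^{-1}$. It follows that
$$\tilde Z=Z+L^{-1}f+i\ep^2L^{-2}g\qquad\text{satisfies}\qquad i\ep^3\cD_\Pi\tilde Z=L\tilde Z+\ep^3\mathcal O_{H^1}.$$
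Therefore $D\la L\tilde Z,\tilde Z\ra=\|\tilde Z\|_{H^1}\,\mathcal O$. Also $\|Z-\tilde Z\|_{H^1}\lesssim\|\Xi\|_{L^2}+|Y|+\mathcal F$.

\step5 Conclusion. Let
$$\cE=\la L\tilde Z,\tilde Z\ra+\|\Upsilon_\perp\|_{L^2}^2+\ep^6\|\nabla\Xi\|_{L^2}^2+\|\Xi\|_{L^2}^2+\eta^2+\ep^6p_1^2+\ep^4p_2^2.$$
The rotation term $\ep^{-1}\Omega\cR$ preserves the norms of $\Xi$, $\nabla\Xi$ and $\Upsilon_\perp$. Hence \eqref{Eeq} follows from \eqref{p} and steps 3 and 4.
\end{proof}

\subsection{Proof of Proposition \ref{inv}}

\step1 A priori bound. Split $Y=Y_++Y_-$, where $Y_+$ lies in the spectral subspace $\mathcal Y_+$ of $\hat\cA$ for $\{\Re\sigma>0\}$. Consider a smooth solution on $[t_1,t_0]$ with $Y_+(t_0)=0$. Let $\cN_\omega$ and $\mathcal F_\omega$ be the suprema of $\cN/\omega$ and $\mathcal F/\omega$. A $K$-weight satisfies
$$\int_0^t\omega\,\frac{ds}s\le\frac{\omega(t)}K,\qquad\int_t^{t_0}\exp\Big(-\int_t^s\frac{\sigma_0}\ep\frac{ds'}{s'}\Big)\omega(s)\frac{ds}s\le\frac{\omega(t)}K.$$
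We diagonalize $\hat\cA$ in \eqref{Yeq}. We integrate $Y_+$ from $t_0$, and we integrate $Y_-$ and $\cE^{1/2}$ from $t_1$. This gives
$$\sup\frac{|Y_+|}\omega\lesssim\frac{\cN_\omega+\mathcal F_\omega}K,\qquad\cN_\omega\lesssim\frac{\cN(t_1)}{\omega(t_1)}+\frac{\cN_\omega}K+\mathcal F_\omega.$$
For $K$ large we conclude that
\be\label{apr}
\cN_\omega\lesssim\mathcal F_\omega
\ee
in two cases: when $\cN(t_1)\lesssim|Y_+(t_1)|$, and when $t_1=0$ and $(X,p_1,p_2)$ is flat.

\step2 Existence. Given $Y\in\mathcal Y_+$, we choose data at $t_1$ with $Z=0$ and $p_1=p_2=0$, and with $\delta$ and $\Xi,\Upsilon\in{\rm Ran}\,\Gamma$ determined by $Y(t_1)=Y$. These data are smooth. By Proposition \ref{state}, $\Re\la\delta,c_0\ra=0$, so $|\eta|\lesssim\ep|\delta|$. Hence $\cN(t_1)\lesssim|Y|$.

The map $Y\mapsto Y_+(t_0)$ is affine on $\mathcal Y_+$. Its linear part is injective, by \eqref{apr} with $F=0$. So there is a solution on $[t_1,t_0]$ with $Y_+(t_0)=0$, and it satisfies \eqref{apr} for every $K$-weight.

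We have $\|X\|_0\lesssim t^{-C}(\cN+\mathcal F)$, and the data satisfy $\|X(t_1)\|_k\lesssim t_1^{-C_k}(\cN(t_1)+|F(t_1)|_k)$. Since $F$ is flat, \eqref{apr} and \eqref{hi} give $\|X(t)\|_k\lesssim_{k,K'}t^{K'}$ for all $k$ and $K'$, uniformly in $t_1$. A subsequence converges as $t_1\to0$ to a flat solution $(X,p_1,p_2)$ with $Y_+(t_0)=0$.

By \eqref{apr} this solution is unique, so $X=\mathbf SF$ is linear in $F$. Finally, \eqref{low} follows from \eqref{apr} and from \eqref{hi} with $k=1,2$. \qed

\section{Closing the nonlinear problem and proof of Theorem \ref{main}}\label{s7}

We look for $E=E_a+u$ and $n=n_a+\dv\xi$. By Proposition \ref{app}, the system \eqref{vz} follows from \eqref{lin} with
$$F=F_a+{\rm NL}(X),\qquad{\rm NL}(X)=(u\dv\xi,\ \nabla|u|^2),$$
where $F_a$ is flat. The Sobolev product estimates give, for $k\ge2$,
\be\label{nl}
\left|\begin{array}{l}
|{\rm NL}(X)|_k\lesssim_k\|X\|_2\|X\|_k\\
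|{\rm NL}(X)-{\rm NL}(X')|_2\lesssim(\|X\|_2+\|X'\|_2)\|X-X'\|_2.
\end{array}\right.
\ee
Fix a large $K\ge2C_*+1$. We define flat iterates by $X_0=0$ and $X_{j+1}=\mathbf S(F_a+{\rm NL}(X_j))$.

\step1 Convergence. We use \eqref{low} with $\omega=t^K$, and \eqref{nl}. For $t_0$ small, the iterates satisfy $\|X_j(t)\|_2\le t^{K-C_*}$. In this norm the iteration is a contraction, with ratio $O(t_0^{K-2C_*})$. Let $X$ be the limit.

\step2 Flatness. For any $K$-weight $\omega$, and with the same $t_0$, the same estimates give
$$\sup\frac{t^{C_*}\|X_{j+1}\|_2}\omega\le C(\omega)+\frac12\sup\frac{t^{C_*}\|X_j\|_2}\omega.$$
Hence $\|X_j(t)\|_2\lesssim_{K'}t^{K'}$ for all $K'$, uniformly in $j$.

Assume that this holds for the norm $\|\cdot\|_{k-1}$, and let $a_j(t)=\sup_{(0,t]}\|X_j\|_k$. By \eqref{hi} and \eqref{nl},
$$a_{j+1}(t)\le r_k(t)+C_k\int_0^ta_j\,ds,$$
where $r_k$ is nondecreasing, independent of $j$, and $O(t^{K'})$ for all $K'$. Thus $a_j\le r_ke^{C_kt}$. By induction on $k$, and by using the equations for the time derivatives, $X$ is flat.

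\step3 Conclusion. The pair $(E,n)$ solves \eqref{vz} and belongs to $\mathcal C^\infty((0,t_0],\cap_kH^k)$. Its energy is finite, because $\pa_tn_a$ is Schwartz and so $\pa_tn\in\dot H^{-1}$. Its mass is conserved and tends to $\mm$ as $t\to0$, so it equals $\mm$. Since $X$ is flat, \eqref{ren}, \eqref{exp} and \eqref{glob} give
$$tE(t,t^{\frac23}\cdot)-\Phi(e^{i\theta}R_\varphi c_0)\to0\ \text{ in every }H^k,\qquad t^{\frac43}n(t,t^{\frac23}\cdot)\to N_P\ \text{ in }L^\infty,$$
with $\theta\sim-3\lambda t^{-1/3}$ and $\varphi\sim-9\Omega_0t^{-1/9}$. Reversing time, with $T=t_0$ and $c_*=\bar c_0$, yields \eqref{asym}. This proves Theorem \ref{main}. \qed

\end{document}
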